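\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Lip}{Lip}
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\begin{document}
\title{Scenery flows and local product structure for self-affine measures with overlaps}
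\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of B\'ar\'any, K\"aenm\"aki, Py\"or\"al\"a and Wu, self-similar measures are uniformly scaling, whatever their overlaps. For non-conformal self-affine measures, convergence of the scenery has been established in separated planar cases by Ferguson, Fraser and Sahlsten, by Almarza and by Kempton. We prove that the scenery of any self-affine measure on $\RR^d$ with simple Lyapunov spectrum converges at almost every point. No separation, irreducibility or domination is assumed. The limit is a linear image of a single ergodic distribution carried by product measures. We also give a strongly separated planar example, with equal exponents, whose scenery diverges almost everywhere. The proof extends Almarza's method: the magnified measure is split into factors that run through the symbolic space at different speeds, and the resulting multiple ergodic average is evaluated with martingale differences.
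\end{abstract}

\section{Introduction}

The \emph{scenery} of a measure at a point is the path traced by its magnifications around that point. The measure is \emph{scaling} if this path has a limiting distribution at almost every point, and \emph{uniformly scaling} if the limit does not depend on the point. These notions grew out of Furstenberg's CP-chains \cite{Fu} and were developed by Gavish \cite{Ga} and Hochman \cite{Ho}. They underlie the theorems of Hochman and Shmerkin on projections and on normal numbers \cite{HS1,HS2}. In the conformal setting convergence was first proved under separation conditions \cite{Ga,Ho,Py1}, and these were eventually removed.

\begin{theorem}[B\'ar\'any, K\"aenm\"aki, Py\"or\"al\"a and Wu \cite{BKPW}]\label{bkpw}
Every self-similar measure on $\RR^d$ is uniformly scaling.
\end{theorem}

Their result also covers self-conformal measures. It leaves open the other basic class of dynamically defined measures. Let $f_i(x)=A_ix+b_i$, $i\in\Lambda$, be finitely many invertible affine maps of $\RR^d$ with $\|A_i\|<1$, and let $p$ be a positive probability vector. The \emph{self-affine measure} is the probability measure satisfying $\mu=\sum_ip_if_i\mu$. Its Lyapunov exponents are those of the random products of the $A_i$. The problem we address is whether such a measure is scaling, and what its scenery looks like.

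The convergence results we know of are planar and require that the pieces do not overlap. Ferguson, Fraser and Sahlsten \cite{FFS} showed that Bernoulli measures on Bedford--McMullen carpets generate ergodic CP-chains, and Almarza \cite{Al} passed from Bernoulli to Gibbs measures. Kempton \cite{Ke} treated separated systems of positive matrices, assuming that certain projections of the measure are absolutely continuous. There the limit is rotated by an angle depending on the point. Py\"or\"al\"a \cite{Py2} described magnifications of separated irreducible planar measures in terms of their slices, and used this to study convolutions.

We solve the problem in every dimension when the exponents are simple.

\begin{theorem}\label{main}
Let $\mu$ be a self-affine measure on $\RR^d$ with $d$ distinct Lyapunov exponents. Then $\mu$ is scaling. More precisely, there is an ergodic distribution $P$, carried by products of $d$ measures on the line, such that at $\mu$-almost every $x$ the measure $\mu$ generates $L_xP$ for some $L_x\in GL_d(\RR)$. If the $A_i$ are diagonal, then $\mu$ is uniformly scaling.
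\end{theorem}

The translations $b_i$ are arbitrary, so exact overlaps are allowed. The hypothesis holds, for example, whenever the $A_i$ generate a Zariski dense subgroup of $GL_d(\RR)$ \cite{GM}. It cannot simply be dropped, so the affine analogue of Theorem \ref{bkpw} is false in general.

\begin{theorem}\label{counter}
Let $\mu$ be the self-affine measure with equal weights for
\[
f_0(x_1,x_2)=\Big(\frac{x_1}2,\frac{x_2}4\Big),\qquad f_1(x_1,x_2)=\Big(\frac{x_1+3}4,\frac{x_2+1}2\Big).
\]
At $\mu$-almost every point, $\mu$ generates no distribution.
\end{theorem}

Theorem \ref{main} is a case of the following statement. It allows repeated exponents when the action on the corresponding Oseledets blocks is conformal (Definition \ref{confblocks}). It also allows quasi-Bernoulli measures, such as Gibbs measures of H\"older potentials on the full shift.

\begin{theorem}\label{general}
Let $\mu$ be the image of a quasi-Bernoulli measure under the coding map of $(f_i)$. Suppose that the Oseledets blocks are conformal, of dimensions $d_1,\dots,d_s$. Then there is an ergodic distribution $P$, carried by products of measures on $\RR^{d_1},\dots,\RR^{d_s}$, such that at $\mu$-almost every $x$ the measure $\mu$ generates $L_xP$ for some $L_x\in GL_d(\RR)$. If the $A_i$ are block diagonal, their blocks are similarities, and different blocks have different exponents, then $\mu$ is uniformly scaling.
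\end{theorem}

The plan of the proof comes from \cite{Al}, which builds on \cite{FFS}. In that paper a magnification is written, up to a small error, as a product of two conditional probabilities that are read at different positions of one symbolic sequence. The resulting double ergodic average is then computed by the martingale method of Derrien and Lesigne \cite{DL}. We do the same with one factor for each Lyapunov exponent.

Three things have to be added. Overlaps mean that balls are no longer unions of cylinders, so the splitting cannot be done by symbolic conditioning. We obtain it by comparing information functions, using Feng's Ledrappier--Young formula \cite{Fe}. Next, the factors themselves must be constructed, which we do with a reverse martingale. Finally, the speeds are now random and are governed by cocycles that are merely measurable. We show that the tail factors of the associated flows are nevertheless almost periodic. The distribution $P$ is obtained by a limiting procedure, and we have no closed formula for it.

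Section \ref{secscenery} sets up the scenery flow and a way of comparing sceneries. Section \ref{secsymbolic} describes the symbolic model and reduces Theorem \ref{general} to a splitting theorem and an ergodic theorem. The ergodic theorem is proved in Section \ref{secergodic}. Section \ref{sectransverse} studies the transverse measures, and Section \ref{secproof} proves the splitting theorem and Theorem \ref{counter}.

\section{Dynamics of magnified measures}\label{secscenery}

\subsection{Preliminaries}

Logarithms are to base $2$. Let $\cM_d$ be the set of Radon measures on $\RR^d$ whose support contains $0$, proportional measures being identified. We represent a class by the measure with $\alpha(\psi_0)=1$, where $\psi_0(z)=\max(1-|z|,0)$, and use the vague topology. Then $\cM_d$ is a $G_\delta$ subset of the space of Radon measures, hence Polish. We use the metric
\[
\dist(\alpha,\beta)=\sum_{i\ge1}2^{-i}\min\big(1,|\alpha(\psi_i)-\beta(\psi_i)|\big),
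\]
where the $\psi_i$ are compactly supported Lipschitz functions that determine vague convergence.

The group $GL_d(\RR)$ acts continuously on $\cM_d$ by push-forward, and Cartesian products $\cM_d\times\cM_{d'}\to\cM_{d+d'}$ are continuous. The notation $2^t\alpha$ always means push-forward by the dilation $z\mapsto2^tz$. This defines the \emph{scenery flow} on $\cM_d$. Probability measures on $\cM_d$, or on products of such spaces, are called \emph{distributions}, and matrices act on them too. A distribution is \emph{ergodic} if it is invariant and ergodic for the scenery flow.

\begin{definition}
Write $\mu-x$ for the translate of $\mu$ by $-x$. We say that $\mu$ \emph{generates} $P$ at $x$ if
\[
\frac1T\int_0^T\delta_{2^t(\mu-x)}\,dt\longrightarrow P\quad\text{weakly as }T\to\infty .
\]
\end{definition}

It is common to replace $2^t(\mu-x)$ by its normalized restriction $\mu_{x,t}$ to the closed unit ball. Our definition implies convergence in that sense. Indeed, a generated $P$ is invariant, so by Fubini's theorem $P$-almost every measure gives zero mass to the unit sphere, and restriction is continuous at such measures. Theorem \ref{counter} will be proved for the $\mu_{x,t}$, so all our results hold with either convention.

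\subsection{Sceneries that agree at most scales}

A \emph{family} is a sequence of measurable maps $t\mapsto\alpha_{T,t}$ from $[0,T]$ to a Polish space, indexed by $T\in\NN$. We view it as a sequence of random variables by choosing $t$ uniformly in $[0,T]$, and we usually omit the indices. It is \emph{tight} if its laws form a relatively compact set. We write $\alpha\approx\beta$ if the distance between $\alpha$ and $\beta$ tends to $0$ in probability as $T\to\infty$. Thus $\mu$ generates $P$ at $x$ exactly when the family $2^t(\mu-x)$ converges in law to $P$.

Prokhorov's theorem and the continuous mapping theorem give the following.

\begin{observation}\label{obs}
If $\alpha\approx\beta$ and $\beta$ is tight, then $\alpha$ is tight and has the same limit laws. If $\alpha_i\approx\beta_i$ are tight for $1\le i\le r$ and $\Phi$ is continuous, then $\Phi(\alpha_1,\dots,\alpha_r)\approx\Phi(\beta_1,\dots,\beta_r)$, and these families are tight.
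\end{observation}

For $R\in\NN$, an \emph{$R$-window} is a half-open cube $C\ni0$ of side $2^R$, subdivided into cubes $D$ of side $2^{-R}$. It is \emph{central} if $0$ has distance at least $R$ from each face. We write $\alpha^C$ for the probability vector $(\alpha(D)/\alpha(C))_D$, chosen arbitrarily if $\alpha(C)=0$.

\begin{lemma}\label{window}
Let $\alpha,\beta$ be families in $\cM_d$, with $\beta$ tight. Suppose that for every $R$ there are $R$-windows $C=C_{T,t}$ such that $\|\alpha^C-\beta^C\|_1\to0$ in probability, and such that the probability that $C$ is not central has upper limit at most $2dR2^{-R}$. Then $\alpha\approx\beta$.
\end{lemma}

\begin{proof}
Let $\psi$ be Lipschitz and supported in $B(0,r)$, and let $R>r$. When $C$ is central, normalize so that $\beta(\psi_0)=1$ and $\alpha(C)=\beta(C)$. Replacing $\psi$ by a constant on each small cube gives
\[
|\alpha(\psi)-\beta(\psi)|\le c_\psi\,\beta(C)\,\|\alpha^C-\beta^C\|_1+c_\psi\,2^{-R}\beta\big(B(0,r+\sqrt d)\big),
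\]
where $c_\psi$ depends only on $d$, $\|\psi\|_\infty$ and $\Lip\psi$. By tightness, the $\beta$-mass of any fixed ball is bounded in probability. Apply the estimate to $\psi_i$ and to $\psi_0$, and let first $T$ and then $R$ tend to infinity. This shows that $\alpha(\psi_i)/\alpha(\psi_0)-\beta(\psi_i)\to0$ in probability.
\end{proof}

To verify the hypothesis we use a classical inequality on Hellinger affinities (compare \cite{BC}).

\begin{lemma}\label{hellinger}
Let $(\cG_i)$ be a filtration and let $\xi_i$ be countably valued and $\cG_{i+1}$-measurable. Let $\bp_i$ be the conditional law of $\xi_i$ given $\cG_i$, and let $\bq_i$ be any $\cG_i$-measurable probability vector. For all $N$ and $v>0$, outside an event of probability at most $e^{-v}$,
\[
\sum_{i<N}\|\bp_i-\bq_i\|_1^2\le4\Big(\sum_{i<N}\log\frac{\bp_i(\xi_i)}{\bq_i(\xi_i)}\Big)^++8v .
\]
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $\sum_\xi\sqrt{\bp_i(\xi)\bq_i(\xi)}\le1-\|\bp_i-\bq_i\|_1^2/8$. Hence
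\[
\prod_{i<N}\sqrt{\bq_i(\xi_i)/\bp_i(\xi_i)}\,\exp\big(\|\bp_i-\bq_i\|_1^2/8\big)
\]
has expectation at most $1$. Now use Markov's inequality.
\end{proof}

We always take $v=\sqrt T$ and apply the lemma to polynomially many instances for each $T\in\NN$. By Borel--Cantelli, almost surely all these instances hold for all large $T$.

\section{The symbolic dynamical setting}\label{secsymbolic}

\subsection{The coding and the Oseledets flag}

Let $\Omega=\Lambda^\ZZ$, with left shift $\sigma$, and let $\cF_n$ be generated by the coordinates $\omega_k$, $k\le n$. We call $\cF_0$ the \emph{past}. Put $f_{\omega|n}=f_{\omega_1}\circ\dots\circ f_{\omega_n}$ and $A_{\omega|n}=A_{\omega_1}\cdots A_{\omega_n}$. The coding map is $\pi(\omega)=\lim_nf_{\omega|n}(0)$.

Let $\PP$ be a shift-invariant probability measure on $\Omega$ that charges every letter and is \emph{quasi-Bernoulli}: for some $\kappa\ge1$ and all words $w,w'$,
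\[
\kappa^{-1}\PP[w]\,\PP[w']\le\PP[ww']\le\kappa\,\PP[w]\,\PP[w'].
\]
Then $\PP$ has density between $\kappa^{-1}$ and $\kappa$ with respect to the product of its marginals on $\{k\le0\}$ and $\{k\ge1\}$. An event $E$ in the future tail satisfies $\PP(E\cap E')\ge\kappa^{-1}\PP(E)\PP(E')$ for all cylinders $E'$, hence for $E'=E^c$. So the tail is trivial and $\PP$ is mixing.

Put $\mu=\pi\PP$, and let $\mu_\omega$ be the conditional law of $\pi$ given $\cF_0$. By stationarity, the conditional law of $\pi$ given $\cF_n$ is $f_{\omega|n}\mu_{\sigma^n\omega}$. For a self-affine measure, $\PP=p^\ZZ$ and $\mu_\omega=\mu$.

Apply Oseledets' theorem to the products $A_{\omega_{-n+1}}\cdots A_{\omega_0}$. It gives numbers $0<\chi_1<\dots<\chi_s$ and an $\cF_0$-measurable flag
\[
\RR^d=V^0_\omega\supset V^1_\omega\supset\dots\supset V^s_\omega=\{0\},\qquad A_{\omega_0}V^j_\omega=V^j_{\sigma^{-1}\omega},
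\]
such that vectors of $V_\omega^{j-1}\setminus V_\omega^j$ are contracted by $2^{-\chi_jn+o(n)}$. The quotients $V^{j-1}_\omega/V^j_\omega$ are the \emph{Oseledets blocks}, and $d_j$ denotes their dimensions. Throughout, a superscript $j$ is an index.

\begin{definition}\label{confblocks}
The blocks are \emph{conformal} if each carries an $\cF_0$-measurable inner product for which the maps induced by $A_{\omega_0}$ are similarities.
\end{definition}

This is automatic when every $d_j=1$, so Theorem \ref{general} contains Theorem \ref{main}. We assume from now on that the blocks are conformal.

\subsection{Triangular frames}

Let $G_j=\RR_{>0}\times\mathrm O(d_j)$ be the group of linear similarities of $\RR^{d_j}$, and write $|u|$ for the ratio of $u\in G_j$. Choose $0<\varrho_-\le\varrho_+<1$ such that all singular values of all $A_i$ lie in $[\varrho_-,\varrho_+]$.

Let $W(\omega)$ be an $\cF_0$-measurable orthogonal matrix whose last $d_{j+1}+\dots+d_s$ columns span $V^j_\omega$, for each $j$. It identifies the $j$-th block with $\RR^{d_j}$. Let $E_j(\omega)$ be an $\cF_0$-measurable matrix of determinant one that carries the standard inner product to a multiple of the one in Definition \ref{confblocks}. Set $E=\diag(E_1,\dots,E_s)$ and $Q=WE$. Then
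\[
B(\omega)=Q(\sigma^{-1}\omega)^{-1}A_{\omega_0}Q(\omega)
\]
is $\cF_0$-measurable and block lower triangular, with diagonal blocks $a^j(\omega)\in G_j$. Put
\[
a^j_n(\omega)=a^j(\sigma\omega)\cdots a^j(\sigma^n\omega),\qquad \mathbf a_n=\diag(a^1_n,\dots,a^s_n).
\]
We can then write
\begin{equation}\label{frames}
A_{\omega|n}\,Q(\sigma^n\omega)=Q(\omega)\,N_n(\omega)\,\mathbf a_n(\omega),
\end{equation}
where $N_n$ is $\cF_n$-measurable and block lower triangular, with identity blocks on the diagonal.

\begin{lemma}\label{cocycle}
\begin{enumerate}
\item[(a)] $\varrho_-\le|a^j|\le\varrho_+$ and $\EE\log|a^j|=-\chi_j$.
\item[(b)] Almost surely, $N_n(\omega)$ converges to an invertible matrix $N(\omega)$.
\item[(c)] There are positive numbers $c^j(w)$, indexed by words, such that $|a^j_n(\omega)|/c^j(\omega_1\dots\omega_n)$ converges almost surely to a limit $\beta^j(\omega)\in(0,\infty)$.
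\end{enumerate}
\end{lemma}

\begin{proof}
Let $B'_j(\omega)$ be the $j$-th diagonal block of the block triangular matrix $W(\sigma^{-1}\omega)^{-1}A_{\omega_0}W(\omega)$. Its singular values lie in $[\varrho_-,\varrho_+]$, and
\[
E_j(\sigma^{-1}\omega)\,a^j(\omega)=B_j'(\omega)\,E_j(\omega).
\]
So $|a^j|^{d_j}=|\det B'_j|$. Since the exponents on the $j$-th block all equal $-\chi_j$, this gives (a).

The same identity shows that $\log\|E_j\circ\sigma\|-\log\|E_j\|$ is bounded. Hence $n^{-1}\log\|E_j(\sigma^n\omega)\|$ converges almost surely, and the limit is $0$ because it is $0$ in probability. So the norms of $E(\sigma^n\omega)^{\pm1}$ and $B(\sigma^n\omega)$ are at most $2^{o(n)}$. Now
\[
N_n^{-1}N_{n+1}=\mathbf a_n\,B(\sigma^{n+1}\omega)\,\mathbf a_{n+1}^{-1}.
\]
For $i>j$, the $(i,j)$ block of this matrix has norm at most $2^{-(\chi_i-\chi_j)n+o(n)}$. The infinite product therefore converges, which is (b).

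For (c), let $k=d_1+\dots+d_j$ and $e=e_1\wedge\dots\wedge e_k$. By \eqref{frames},
\[
\|\wedge^kA_{\omega|n}\|=\big\|\wedge^k(Q(\omega)N_n)\circ\wedge^k\big(\mathbf a_nE(\sigma^n\omega)^{-1}\big)\big\|.
\]
The last factor multiplies $e$ by $\pm\prod_{i\le j}|a_n^i|^{d_i}$. It preserves $e^\perp$, where its norm is exponentially smaller. So $\|\wedge^kA_{\omega|n}\|/\prod_{i\le j}|a_n^i|^{d_i}$ tends to $\|\wedge^k(QN)e\|\in(0,\infty)$. Divide the statements for $j$ and $j-1$ and take the $d_j$-th root.
\end{proof}

\subsection{Conditional measures and their dimensions}

Write $y(\omega)=Q(\omega)^{-1}\pi(\omega)=(y_1,\dots,y_s)$, with $y_j\in\RR^{d_j}$, and put $y_{<j}=(y_1,\dots,y_{j-1})$. By \eqref{frames},
\begin{equation}\label{coordinates}
y(\omega)-N_n(\omega)\,\mathbf a_n(\omega)\,y(\sigma^n\omega)\quad\text{is $\cF_n$-measurable.}
\end{equation}

\begin{definition}
The $j$-th \emph{transverse measure} $\theta^j_\omega\in\cM_{d_j}$ is the conditional law of $y_j$ given $\cF_0$ and $y_{<j}$, translated by $-y_j(\omega)$.
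\end{definition}

We need one result from dimension theory. It holds for every ergodic $\PP$ and needs no separation. An earlier version for self-affine measures with simple spectrum is in \cite{BK}.

\begin{theorem}[Feng {\cite[Theorems 1.3 and 1.4]{Fe}}]\label{feng}
There are constants $\gamma_1,\dots,\gamma_s\ge0$ such that, for almost every $\omega$ and every $j$:
\begin{enumerate}
\item the conditional law of $(y_1,\dots,y_j)$ given $\cF_0$ has local dimension $\gamma_1+\dots+\gamma_j$ at $(y_1,\dots,y_j)(\omega)$;
\item $\theta^j_\omega$ has local dimension $\gamma_j$ at $0$.
\end{enumerate}
\end{theorem}

Up to linear changes of coordinates, these are the projections to $(V^j_\omega)^\perp$ of $\mu_\omega$ and of its conditional measures on translates of $V^{j-1}_\omega$. That is how they appear in \cite{Fe}.

\subsection{Reduction to two symbolic theorems}

A measurable map $\tau$ from $\Omega$ to a space on which $G_j$ acts is \emph{equivariant} if $\tau_\omega=a^j(\sigma\omega)\tau_{\sigma\omega}$ almost surely. Then $\tau_\omega=a^j_n(\omega)\tau_{\sigma^n\omega}$, so $2^t\tau_\omega$ is a bounded distortion of $\tau_{\sigma^n\omega}$ for some $n\sim t/\chi_j$. This is the sense in which the factors below move at different speeds.

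\begin{theorem}\label{split}
There are equivariant maps $\tau^j:\Omega\to\cM_{d_j}$ such that, for almost every $\omega$,
\[
2^t(\mu-\pi(\omega))\approx Q(\omega)N(\omega)\big(2^t\tau^1_\omega\times\dots\times2^t\tau^s_\omega\big).
\]
\end{theorem}

\begin{theorem}\label{average}
Let $\tau^j:\Omega\to\cM_{d_j}$ be equivariant. There is an ergodic distribution $\widehat P$ on $\prod_j\cM_{d_j}$ with the following property. For almost every $\omega$, the family $(2^t\tau^1_\omega,\dots,2^t\tau^s_\omega)$ converges in law to a distribution $\widehat P_\omega=u\widehat P$, for some $u=u(\omega)\in\prod_jG_j$. The map $\omega\mapsto\widehat P_\omega$ is $\cF_0$-measurable.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{general}]
Let $P$ be the image of $\widehat P$ under the product map. It is ergodic. By the two theorems, $\mu$ generates $Q(\omega)N(\omega)u(\omega)P$ at $\pi(\omega)$ for almost every $\omega$.

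In the block diagonal case we may take $Q$ to be a constant permutation matrix, and then $N=I$. The distribution generated at $\pi(\omega)$ is thus $\cF_0$-measurable. It is also a function of $(\omega_k)_{k\ge1}$. Since $\PP$ is equivalent to the product of its two marginals, it is almost surely constant.
\end{proof}

\section{Ergodic theorems}\label{secergodic}

\subsection{Suspension flows and their tails}

In this subsection $j$ is fixed and omitted. The map
\[
\tilde\sigma(\omega,u)=(\sigma\omega,u\,a(\sigma\omega))
\]
preserves the product of $\PP$ and Haar measure on $\Omega\times G$. Each orbit meets
\[
Y=\{(\omega,u):|a(\omega)|<|u|\le1\}
\]
exactly once. Write $[\omega,u]$ for the point of $Y$ on the orbit of $(\omega,u)$. The set $Y$ has finite measure, which we normalize. The group $G$ acts on $Y$ by $g[\omega,u]=[\omega,gu]$ and preserves this measure. Let $S_t$ be the action of $2^t$. If $2^t|g|>1$, then $[\omega,2^tg]=(\sigma^n\omega,2^tg\,a_n(\omega))$, where
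\begin{equation}\label{stopping}
n=n(t)=\min\{n\ge1:2^t|g|\,|a_n(\omega)|\le1\}.
\end{equation}
This is a bounded stopping time for $(\cF_n)$, and $n(t)/t\to1/\chi$ almost surely.

Let $\cA$ be the $\sigma$-algebra on $Y$ generated by $u$ and the past of $\omega$, and put $\cA_K=S_K^{-1}\cA$ for $K\in\RR$. Because $a$ is $\cF_0$-measurable, the $\cA_K$ increase with $K$. Together they generate the Borel sets. The \emph{tail} $\cT=\bigcap_K\cA_K$ is $G$-invariant, since rotations preserve $\cA$ and commute with $S_t$.

An equivariant $\tau:\Omega\to\cM_{d_j}$ defines a map $\Psi[\omega,u]=u\tau_\omega$ on $Y$ that commutes with $G$.

\begin{lemma}\label{taillaw}
There is an $\cF_0$-measurable equivariant map $\omega\mapsto m_\omega$, with values in the distributions on $\cM_{d_j}$, such that the conditional law of $\Psi$ given $\cT$ equals $um_\omega$ at almost every $[\omega,u]$.
\end{lemma}

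\begin{proof}
Let $m(\omega,u)$ be the conditional law at $[\omega,u]$. For each $g\in G$ we have $m(\omega,gu)=g\,m(\omega,u)$ almost everywhere, because $\cT$ is $G$-invariant. By Fubini's theorem, $u^{-1}m(\omega,u)$ agrees almost everywhere with a function $m_\omega$ of $\omega$ alone. It is $\cF_0$-measurable because $\cT\subset\cA$. It is equivariant because $m\circ\tilde\sigma=m$.
\end{proof}

The next lemma replaces the classical dichotomy between the K-property and periodicity for suspensions with H\"older roof functions (see \cite{Ra}). Our roof need not be continuous, and Lemma \ref{cocycle}(c) takes the place of regularity.

\begin{lemma}\label{compact}
Let $G$ act continuously on a Polish space $Z$, and let $m:\Omega\to Z$ be $\cF_0$-measurable and equivariant. Then there is $z\in Z$, fixed by an element of $G$ of ratio less than $1$, such that $m_\omega\in Gz$ almost surely.
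\end{lemma}

\begin{proof}
Let $\eta$ have law $\PP$. Obtain $\omega$ from $\eta$ by deleting the last $k$ symbols of the past:
\[
\omega_i=\eta_i\quad(i\ge1),\qquad\omega_i=\eta_{i-k}\quad(i\le0).
\]
The law of $\omega$ is at most $\kappa^2\PP$, for every $k$. Since $\omega$ and $\sigma^{-k}\eta$ have the same past, $m_\omega=a_k(\sigma^{-k}\eta)m_\eta$. Therefore
\[
m_{\sigma^n\omega}=g_n\,m_{\sigma^n\eta},\qquad g_n=a_n(\omega)^{-1}a_k(\sigma^{-k}\eta)\,a_n(\eta).
\]
Since $\omega$ and $\eta$ have the same future, Lemma \ref{cocycle}(c) gives, almost surely,
\[
|g_n|\longrightarrow r:=|a_k(\sigma^{-k}\eta)|\,\frac{\beta(\eta)}{\beta(\omega)}\le\varrho_+^k\,\frac{\beta(\eta)}{\beta(\omega)} .
\]
The last quotient is bounded in probability, uniformly in $k$. Fix $k$ so large that $r<1$ with positive probability.

The sequences $\sigma^n\omega$ and $\sigma^n\eta$ have laws at most $\kappa^2\PP$, and they agree at all coordinates greater than $-n$. Approximating $m$ by functions of finitely many coordinates, we find that $\dist(m_{\sigma^n\omega},m_{\sigma^n\eta})\to0$ in probability. The function
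\[
\Phi(r,z)=\min_{U\in\mathrm O(d_j)}\dist(rUz,z)
\]
is continuous, and we have shown that $\Phi(|g_n|,m_{\sigma^n\eta})\to0$ in probability. By mixing, $(|g_n|,m_{\sigma^n\eta})$ converges in law to $(r,m')$, where $m'$ has the law of $m$ and is independent of $r$. Hence $\Phi(r,m')=0$ almost surely.

By Fubini's theorem there is a number $r_0<1$ such that almost every $m_\omega$ is fixed by an element of ratio $r_0$. Its orbit is then the compact set $\{um_\omega:r_0\le|u|\le1\}$. This set is a measurable, shift-invariant function of $\omega$ with values in the compact subsets of $Z$. By ergodicity it is almost surely constant.
\end{proof}

\subsection{Convergence of the multiple averages}

We now prove Theorem \ref{average}. Let $Y_j$, $\Psi^j$, $\cA^j_K$ and $m^j_\omega$ be the objects constructed above for the index $j$. By Lemma \ref{compact}, $m^j_\omega=u_j(\omega)z_j$, where the distribution $z_j$ is fixed by some $r_jU_j\in G_j$ with $r_j<1$.

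Let $H_j$ be the closed abelian subgroup of $G_j$ generated by $\RR_{>0}$ and $U_j$. The path $t\mapsto2^tz_j$ factors through the compact abelian group $H_j/\langle r_jU_j\rangle$. One-parameter subgroups of compact abelian groups equidistribute in their closures, so the invariant distribution
\[
\widehat P=\lim_{T\to\infty}\frac1T\int_0^T2^tz_1\otimes\dots\otimes2^tz_s\,dt
\]
exists. As scalars are central in $G_j$, we also get
\begin{equation}\label{periodicpart}
\widehat P_\omega:=\lim_{T\to\infty}\frac1T\int_0^T2^tm^1_\omega\otimes\dots\otimes2^tm^s_\omega\,dt=u(\omega)\widehat P .
\end{equation}
This is $\cF_0$-measurable.

Fix a countable convergence-determining class of products $F_1\otimes\dots\otimes F_s$, with $F_j$ continuous on $\cM_{d_j}$ and $|F_j|\le1$. For one such product, define functions on $Y_j$ by
\[
\phi^j=F_j\circ\Psi^j,\qquad\phi^j_K=\EE[\phi^j\mid\cA^j_K],\qquad\bar\phi^j[\omega,u]=(um^j_\omega)(F_j).
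\]
We use the following version of $\phi_K^j$. Let $h^j(\omega,u)$ be the integral of $F_j(u\tau^j)$ against $\PP(\,\cdot\mid\cF_0)(\omega)$. The condition defining $Y_j$ involves only $u$ and the past, so
\begin{equation}\label{version}
\phi^j_K(\zeta)=h^j(\omega',2^{-K}u')\qquad\text{when }S_K\zeta=(\omega',u').
\end{equation}

By martingale convergence, $\phi^j_K\to\phi^j$ and $\phi^j_{-K}\to\bar\phi^j$ in $L^1$ as $K\to\infty$. By Birkhoff's theorem, the functions
\[
\delta^j_K(\zeta)=\limsup_{T\to\infty}\frac1T\int_0^T\big(|\phi^j-\phi^j_K|+|\bar\phi^j-\phi^j_{-K}|\big)(S_t\zeta)\,dt
\]
tend to $0$ in $L^1$. Along a subsequence of $K$ they tend to $0$ almost everywhere, for every $j$. By Fubini's theorem we can fix $g=(g_j)\in\prod_jG_j$ such that this holds at $\zeta=[\omega,g_j]$ for almost every $\omega$, for all $j$ and all products in our class.

Let $\xi^j_t$, $\xi^{j,K}_t$ and $\bar\xi^j_t$ be the values of $\phi^j$, $\phi^j_K$ and $\bar\phi^j$ at $[\omega,2^tg_j]$. Let $n_j(t)$ be the stopping time \eqref{stopping} for $a^j$ and $g_j$. Then $\xi^j_t=F_j(2^tg_j\tau^j_\omega)$, and $\bar\xi^j_t$ is $\cF_0$-measurable. For $t+K$ larger than a constant, \eqref{version} and stationarity give
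\begin{equation}\label{martingale}
\xi^{j,K}_t=\EE\big[\xi^j_t\mid\cF_{n_j(t+K)}\big].
\end{equation}

We claim that for each $j$, almost surely,
\begin{equation}\label{onestep}
\frac1T\int_0^T\Big(\prod_{i<j}\bar\xi^i_t\Big)\big(\xi^j_t-\bar\xi^j_t\big)\Big(\prod_{i>j}\xi^i_t\Big)\,dt\longrightarrow0 .
\end{equation}
Fix $K>0$, and let $\Gamma_t$ be the event that $n_i(t+K)\le n_j(t-K)$ for all $i>j$. Since $\chi_i>\chi_j$ for $i>j$, almost surely $\Gamma_t$ holds for all large $t$. Up to an error with upper limit at most $\sum_i\delta^i_K[\omega,g_i]$, we may therefore replace the integrand, for $t$ larger than a constant $t_0$, by
\[
X_t=\big(\xi^{j,K}_t-\xi^{j,-K}_t\big)\cdot\mathbf 1_{\Gamma_t}\prod_{i<j}\bar\xi^i_t\prod_{i>j}\xi^{i,K}_t .
\]
The expression after the dot is $\cF_{n_j(t-K)}$-measurable. By \eqref{martingale}, $X_t$ is $\cF_{n_j(t+K)}$-measurable and has conditional mean zero given $\cF_{n_j(t-K)}$. Thus $\EE X_tX_{t'}=0$ whenever $|t-t'|\ge2K$, and $T^{-1}\int_{t_0}^TX_t\,dt$ has second moment $O(1/T)$. It tends to $0$ almost surely along the squares by Borel--Cantelli, and then along all $T$ because $|X_t|\le2$. Letting $K\to\infty$ along the chosen subsequence proves \eqref{onestep}.

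Summing \eqref{onestep} over $j$ shows that $\prod_j\xi_t^j$ and $\prod_j\bar\xi^j_t$ have the same limiting average. By \eqref{periodicpart}, the family $(2^tg_j\tau^j_\omega)_j$ converges in law to $g\widehat P_\omega$. Applying $g^{-1}$ gives the convergence asserted in Theorem \ref{average}.

\subsection{Ergodicity}

It remains to show that $\widehat P$ is ergodic. Give $\prod_jY_j$ the product measure and the diagonal flow, and let $b$ be a bounded invariant function. By invariance, the $L^1$ distance from $b$ to its conditional expectation on $\bigotimes_j\cA^j_K$ does not depend on $K$. This distance tends to $0$ as $K\to\infty$, so it vanishes for every $K$. Hence
\[
\EE\Big[b\prod_j\phi^j\Big]=\EE\Big[b\prod_j\phi^j_{-K}\Big]\longrightarrow\EE\Big[b\prod_j\bar\phi^j\Big].
\]
So $\prod_j\phi^j$ and $\prod_j\bar\phi^j$ have the same ergodic averages almost everywhere. As in \eqref{periodicpart}, it follows that for almost every $(\zeta_j)_j$ the point $(\Psi^j(\zeta_j))_j$ is generic for $u\widehat P$, for some $u\in\prod_jG_j$.

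The law of this point is invariant under the scenery flow. By the ergodic decomposition, the point is almost surely generic for an ergodic distribution. So some $u\widehat P$ is ergodic. Since $u$ commutes with the flow, $\widehat P$ is ergodic. This completes the proof of Theorem \ref{average}.\qed

\section{Transverse measures}\label{sectransverse}

\subsection{The stationary limit}

We again fix $j$ and omit it from $a$, $\theta$ and $\tau$. Put
\[
\tau^{(n)}_\omega=a_n(\sigma^{-n}\omega)^{-1}\,\theta_{\sigma^{-n}\omega}.
\]
This is the transverse measure of $n$ steps ago, magnified to the present scale. In the presence of overlaps these measures need not agree near $0$. We show that they converge nevertheless, by observing the point through uniform noise. The use of martingale convergence together with Maker's ergodic theorem is familiar from the conformal theory \cite{Ho,BKPW} and from \cite{Al}.

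\begin{lemma}\label{leaf}
Almost surely, $\tau^{(n)}_\omega$ converges in $\cM_{d_j}$ to a limit $\tau_\omega$, and $\tau$ is equivariant. For almost every $\omega$ and every sequence of nonnegative integers $n_T=o(T)$,
\begin{equation}\label{maker}
2^ta_{n_T}(\omega)\,\theta_{\sigma^{n_T}\omega}\approx2^t\tau_\omega .
\end{equation}
\end{lemma}

\begin{proof}
On $Y$, let $\cB$ be generated by $u$, the past of $\omega$, and $y_{<j}(\omega)$. Let $X(\omega,u)=u\,y_j(\omega)$. The conditional law of $X$ given $\cB$, translated by $-X$, is $u\theta_\omega$. For $K\ge0$ put
\[
\cB_K=S_{-K}^{-1}\cB,\qquad X_K=2^K\,X\circ S_{-K}.
\]
We have $S_{-K}(\omega,u)=(\sigma^{-n}\omega,\,2^{-K}u\,a_n(\sigma^{-n}\omega)^{-1})$ for a $\cB$-measurable integer $n=n_K\ge0$. So the conditional law of $X_K$ given $\cB_K$, translated by $-X_K$, is $u\tau^{(n_K)}_\omega$.

Apply \eqref{coordinates} at $\sigma^{-n}\omega$ and use triangularity. This shows that $\cB_K\subset\cB$ and that $X_K-X$ is $\cB$-measurable. Composing with the flow, we see that for $K'>K$ we have $\cB_{K'}\subset\cB_K$, and $X_{K'}-X_K$ is $\cB_K$-measurable.

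Fix an integer $R\ge4$. Let $v$ be uniform in $J=[-R,R]^{d_j}$ and independent of $(\omega,u)$. By the preceding paragraph, the $\sigma$-algebras $\cB'_K$ generated by $\cB_K$ and $X_K-v$ decrease with $K$. By Bayes' formula, the conditional law of $v$ given $\cB'_K$, translated by $-v$, is the normalized restriction of $u\tau_\omega^{(n_K)}$ to $J-v$.

Let $K\to\infty$ through the multiples of $\log(1/\varrho_+)$. Then $n_K\to\infty$ with increments at most $1$. By the reverse martingale theorem, the conditional laws of $v$ almost surely converge weakly to the conditional law given $\bigcap_K\cB'_K$. The support of the latter contains $v$ almost surely.

Thus, for almost every $(\omega,u)$ and every $R$, there is $v\in\frac12J$ such that the normalized restrictions of $u\tau^{(n)}_\omega$ to $J-v$ converge to a measure with $0$ in its support. Since $J-v\supset\frac12J$ and $R$ is arbitrary, $u\tau^{(n)}_\omega$ converges in $\cM_{d_j}$. Hence so does $\tau^{(n)}_\omega$. Equivariance follows from $\tau^{(n)}_\omega=a(\sigma\omega)\tau^{(n+1)}_{\sigma\omega}$.

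For the last assertion, put
\[
e_I(\omega)=\sup_{i\ge I}\ \sup_{\varrho_-\le|u|\le1}\dist(u\tau^{(i)}_\omega,u\tau_\omega).
\]
Then $e_I\le1$ and $e_I\to0$ almost surely. For $t>0$ let $\nu=n(t)$ be given by \eqref{stopping} with $g=1$, and let $u=2^ta_\nu(\omega)$. If $\nu\ge n_T$, the two sides of \eqref{maker} are $u\tau^{(\nu-n_T)}_{\sigma^\nu\omega}$ and $u\tau_{\sigma^\nu\omega}$. Their distance is at most $e_I(\sigma^\nu\omega)$ once $\nu\ge n_T+I$, and this fails only for a set of $t$ of length $o(T)$. Each value of $\nu$ occupies an interval of $t$ of bounded length, and $\nu=O(T)$. By Birkhoff's theorem, the mean distance over $[0,T]$ has upper limit $O(\EE e_I)$. Let $I\to\infty$.
\end{proof}

\subsection{Information in eccentric boxes}

By Fubini's theorem we can translate the dyadic grid so that, almost surely, all real coordinates of $\pi(\omega)$ and $y(\omega)$ are normal in base $2$ relative to it. All dyadic cubes will refer to this grid. Those of \emph{level} $m$ have side $2^{-m}$.

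The map $z'\mapsto2^m(z'-z)$ sends the cube of level $m-R$ containing $z$ to an $R$-window. We call it the \emph{window of $z$ at level $m$}. Its subcubes correspond to the cubes of level $m+R$. If a point of $\RR^{d'}$ has normal coordinates, the levels at which its window is not central have upper density at most $2d'R2^{-R}$.

Let $D_j^m$ be the cube of level $m$ containing $y_j$. For $k=(k_1,\dots,k_s)$, write $D^k=(D_i^{k_i})_{i\le s}$ and $D^k_{<j}=(D_i^{k_i})_{i<j}$. Adding an integer to $k$ means adding it to each entry. For a countably valued $\xi$, the information function $I(\xi\mid\cG)$ is minus the logarithm of the conditional probability, given $\cG$, of the observed value of $\xi$.

\begin{lemma}\label{info}
Almost surely, as $T\to\infty$,
\[
I(D_j^m\mid\cF_0,y_{<j})=\gamma_jm+o(T),\qquad I(D_j^m\mid\cF_0,D^k_{<j})=\gamma_jm+o(T),
\]
uniformly over $0\le m\le2T$ and over $k$ with $m\le k_i\le2T$ for $i<j$. Consequently $I(D^k\mid\cF_0)=\sum_j\gamma_jk_j+o(T)$, uniformly over $2T\ge k_1\ge\dots\ge k_s\ge0$.
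\end{lemma}

\begin{proof}
By normality, the cube of level $m$ around our point contains the ball of radius $2^{-m-o(m)}$ centred there. So Theorem \ref{feng} holds with cubes in place of balls. Its second part gives the first estimate. Its first part, for $j$ and $j-1$, gives the second estimate when $k_i=m$ for all $i<j$.

If $\cG\subset\cG'$, then $2^{I(\xi\mid\cG')-I(\xi\mid\cG)}$ has expectation at most $1$. Hence $I(\xi\mid\cG')\le I(\xi\mid\cG)+\sqrt T$ outside an event of probability $2^{-\sqrt T}$. For general $k$, the $\sigma$-algebra generated by $\cF_0$ and $D^k_{<j}$ lies between the two just treated. There are polynomially many pairs $(m,k)$, so Borel--Cantelli gives the second estimate. The last assertion is the chain rule.
\end{proof}

Fix $R$. Let $\bp_k$ be the conditional law of $D^{k+R}$ given $\cF_0$ and $D^{k-R}$. Let $\bp^j_m$ be the conditional law of $D_j^{m+R}$ given $\cF_0$, $y_{<j}$ and $D_j^{m-R}$. If $C$ is the product of the windows of the $y_j$ at levels $k_j$, then
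\begin{equation}\label{identify}
\bp_k=\Big(\diag(2^{k_j})\big(Q(\omega)^{-1}\mu_\omega-y(\omega)\big)\Big)^C,\qquad
\bigotimes_j\bp^j_{k_j}=\Big(\prod_j2^{k_j}\theta^j_\omega\Big)^C .
\end{equation}
The next lemma says that these vectors are close, provided the levels $k_j$ are far apart.

\begin{lemma}\label{product}
For each $R$, almost surely,
\[
\sum_{i=0}^{\ell-1}\Big\|\bp_{k+i}-\bigotimes_j\bp^j_{k_j+i}\Big\|_1^2=o(T),
\]
uniformly over $k$ and $\ell$ satisfying
\begin{equation}\label{cone}
R\le k_s,\qquad k_j+\ell+2R\le k_{j-1}\quad(2\le j\le s),\qquad k_1+\ell\le T .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to sum over one residue class of $i$ modulo $2R$. Suppose it has $M$ elements in $[0,\ell)$. Let $\bq^j_i$ be the conditional law of $D_j^{k_j+i+R}$ given $\cF_0$, $D_j^{k_j+i-R}$ and $D^{k-R}_{<j}$. In this definition, the precision to which $y_{<j}$ is known does not change with $i$.

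Evaluate all probability vectors at the observed cubes. Along the residue class, the sums of $-\log\bq^j_i$, of $-\log\bp^j_{k_j+i}$ and of $-\log\bp_{k+i}$ each telescope to a difference of two information functions. Lemma \ref{info} applies to all of these. For the first sum this is because \eqref{cone} gives $k_j+i+R\le k_h-R$ for $h<j$. Up to errors $o(T)$, the three sums equal
\[
2RM\gamma_j,\qquad2RM\gamma_j,\qquad2RM\sum_j\gamma_j .
\]

Now apply Lemma \ref{hellinger} along the residue class in two ways. First use the filtration generated by $\cF_0$ and $D^{k+i-R}$, for which $\bigotimes_j\bq^j_i$ is adapted. This gives $\sum_i\|\bp_{k+i}-\bigotimes_j\bq^j_i\|_1^2=o(T)$. Then use the filtration generated by $\cF_0$, $y_{<j}$ and $D_j^{k_j+i-R}$, for which $\bq^j_i$ is adapted. This gives $\sum_i\|\bp^j_{k_j+i}-\bq^j_i\|_1^2=o(T)$. The $\ell^1$ distance between two products is at most the sum of the distances between their factors, and the lemma follows.
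\end{proof}

\section{Proof of the main result}\label{secproof}

We prove Theorem \ref{split} in three steps.
\begin{enumerate}
\item Conditioning on $\cF_n$ with $n=o(T)$ changes the scenery at only $o(T)$ of the first $T$ scales.
\item Pulling back by $f_{\omega|n}$ turns a ball into a box whose levels differ by amounts of order $n$. We choose $n$ so that Lemma \ref{product} at $\sigma^n\omega$ is accurate enough to exploit these gaps.
\item The resulting product of transverse measures is identified by Lemma \ref{leaf}.
\end{enumerate}

\subsection{Conditioning on an initial word}

\begin{lemma}\label{cheap}
For almost every $\omega$, put $x=\pi(\omega)$ and $\nu_n=f_{\omega|n}\mu_{\sigma^n\omega}$. If $n_T=o(T)$ and the family $2^t(\nu_{n_T}-x)$ is tight, then $2^t(\mu-x)\approx2^t(\nu_{n_T}-x)$.
\end{lemma}

\begin{proof}
Recall that $\nu_n$ is the conditional law of $\pi$ given $\cF_n$. The quasi-Bernoulli property gives
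\[
\nu_n\le\frac{\mu_\omega}{\PP([\omega_1\dots\omega_n]\mid\cF_0)}\le\frac{\kappa^2\mu}{\PP[\omega_1\dots\omega_n]}\le2^{c(n+1)}\mu
\]
for a constant $c$.

Fix $R$, an integer $n\le T$, and a residue class of levels modulo $2R$. Apply Lemma \ref{hellinger} to the filtration that starts with $\cF_n$ and successively reveals the cubes containing $x$ at these levels, up to level $T+R$. Take for $\bq_i$ the corresponding conditional laws under $\mu$. The sum of logarithms telescopes to $\log(\nu_n(D)/\mu(D))\le c(n+1)$, where $D$ is the last cube revealed.

Let $C_m$ be the window of $x$ at level $m$. Summing over residue classes, we obtain almost surely, for all large $T$ and all $n\le T$,
\[
\sum_{m=R}^T\big\|(2^m(\mu-x))^{C_m}-(2^m(\nu_n-x))^{C_m}\big\|_1^2=O_R\big(n+\sqrt T\big).
\]
Lemma \ref{window} now gives the conclusion with $\lfloor t\rfloor$ in place of $t$. The factors $2^{\pm(t-\lfloor t\rfloor)}$ range over a compact set, so Observation \ref{obs} lets us pass between the two.
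\end{proof}

\subsection{From conditional measures to products}

\begin{proof}[Proof of Theorem \ref{split}]
Let $\tau^j$ be given by Lemma \ref{leaf}. By Theorem \ref{average}, each family $2^t\tau^j_\omega$ is almost surely tight.

We first choose $n$. Let $\varepsilon_R(\omega,T)$ be the sum of two quantities. The first is $1/T$ times the largest of the sums in Lemma \ref{product}, over $k$ and $\ell$ satisfying \eqref{cone}. The second is the positive part of
\[
\frac1T\sum_j\#\{R\le m\le T:\text{the window of $y_j$ at level $m$ is not central}\}-2dR2^{-R}.
\]
Then $\varepsilon(\omega,T)=\sum_R2^{-R}\min(1,\varepsilon_R(\omega,T))$ tends to $0$ almost surely.

For each $\delta\in\{1/2,1/3,\dots\}$ there is a set of positive measure on which $\varepsilon(\cdot,T)\le\delta^2$ for all $T$ beyond a fixed threshold. By Birkhoff's theorem, for almost every $\omega$ and all large $T$, some $\sigma^n\omega$ with $\delta T\le n\le2\delta T$ lies in this set. Let $\delta$ tend to $0$ slowly enough with $T$. For almost every $\omega$ we obtain $n=n_T$ such that, with $\omega'=\sigma^n\omega$,
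\begin{equation}\label{choice}
n\to\infty,\qquad n=o(T),\qquad\varepsilon_R(\omega',T)=o(n/T)\quad\text{for each }R .
\end{equation}

Fix such an $\omega$ and put $x=\pi(\omega)$. Define
\[
k_j=\lfloor t\rfloor+\lfloor\log|a^j_n(\omega)|\rfloor,\qquad2^t\mathbf a_n(\omega)=U\diag(2^{k_j}).
\]
The matrix $U=U_{T,t}$ is block diagonal, and its blocks are similarities with ratios in $[1,4]$. So it stays in a compact subset of $GL_d(\RR)$. By \eqref{maker} and Observation \ref{obs},
\begin{equation}\label{stepone}
U\prod_j2^{k_j}\theta^j_{\omega'}=\prod_j2^ta^j_n(\omega)\theta^j_{\omega'}\approx\prod_j2^t\tau^j_\omega .
\end{equation}
In particular, the family $\prod_j2^{k_j}\theta^j_{\omega'}$ is tight.

By Lemma \ref{cocycle}(a), $k_{j-1}-k_j=(\chi_j-\chi_{j-1})n+o(n)$. Let $\ell=\lfloor c'n\rfloor$, where $c'>0$ is smaller than every $\chi_j-\chi_{j-1}$, and fix $R$. Discard $O(n)$ values of $\lfloor t\rfloor$ at the two ends of $[0,T]$, and divide the others into at most $T/\ell$ runs of $\ell$ consecutive integers. For large $T$, the vector $k$ at the start of each run satisfies \eqref{cone}.

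Let $C$ be the product of the windows of the $y_j(\omega')$ at levels $k_j$. The squared distances between the two vectors in \eqref{identify}, taken at $\omega'$ and summed over all runs, total at most
\[
\frac T\ell\cdot T\,\varepsilon_R(\omega',T)=o(T),
\]
by \eqref{choice}. Also by \eqref{choice}, the proportion of $t$ for which $C$ is not central has upper limit at most $2dR2^{-R}$. Lemma \ref{window} therefore gives
\begin{equation}\label{steptwo}
\diag(2^{k_j})\big(Q(\omega')^{-1}\mu_{\omega'}-y(\omega')\big)\approx\prod_j2^{k_j}\theta^j_{\omega'} .
\end{equation}

Finally, \eqref{frames} shows that
\[
2^t(\nu_n-x)=2^tA_{\omega|n}\big(\mu_{\omega'}-\pi(\omega')\big)
=Q(\omega)N_n(\omega)\,U\diag(2^{k_j})\big(Q(\omega')^{-1}\mu_{\omega'}-y(\omega')\big).
\]
We know that $N_n(\omega)\to N(\omega)$. By \eqref{stepone}, \eqref{steptwo} and Observation \ref{obs},
\[
2^t(\nu_n-x)\approx Q(\omega)N(\omega)\prod_j2^t\tau^j_\omega ,
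\]
and these families are tight. Lemma \ref{cheap} allows us to replace $\nu_n$ by $\mu$.
\end{proof}

Theorems \ref{general} and \ref{main} are now proved.

\subsection{Proof of the divergence result}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $x=\pi(\omega)$. Let $w_n$ and $h_n$ be the width and height of the rectangle $\Delta_n=f_{\omega|n}([0,1]^2)$, and put $l_n=\max(w_n,h_n)$. Then $Z_n=\log(w_n/h_n)$ is a simple symmetric random walk, and $l_n/4\le l_{n+1}\le l_n/2$.

In each coordinate, the two children of a rectangle are separated by a quarter of the corresponding side. Hence points of $\operatorname{supp}\mu$ outside $\Delta_n$ are at distance at least $l_n/2$ from $x$.

For $r=2^{-t}<1/2$, let $n$ be the largest integer with $l_n>2r$, so that $l_n\le8r$. Each $n$ corresponds to an interval of $t$ of length between $1$ and $2$. The closed ball $B(x,r)$ meets $\operatorname{supp}\mu$ only within $\Delta_n$, so its mass is at most $2^{-n}$. Consider the continuous function $\Phi(\alpha)=\int|z_1|\,d\alpha(z)$ on probability measures on the unit ball. We always have
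\[
\Phi(\mu_{x,t})\le w_n/r\le8\cdot2^{Z_n}.
\]
On the other hand, $l_{n+4}\le r/2$, so $\Delta_{n+4}\subset B(x,r)$. The child of $\Delta_{n+4}$ not containing $x$ has mass $2^{-n-5}$, and its horizontal distance from $x$ is at least $4^{-5}w_n$. If $Z_n\ge0$, then $w_n>2r$, and so
\[
\Phi(\mu_{x,t})\ge2^{-5}\cdot2^{-9}=2^{-14}.
\]

Fix $\epsilon\in(0,1)$. By Donsker's theorem, the event that $Z_n\ge\sqrt M$ for all $n\in[\epsilon M,M]$ has probability bounded below for large $M$. So it occurs for infinitely many $M$ with positive probability, and hence almost surely by the Hewitt--Savage law. The same holds for $-Z_n$. As $\epsilon$ is arbitrary, the averages $T^{-1}\int_0^T\Phi(\mu_{x,t})\,dt$ almost surely have upper limit at least $2^{-14}$ and lower limit $0$.
\end{proof}

\section{Concluding remarks}

In the plane, Theorem \ref{general} applies to every self-affine measure whose linear parts preserve no finite union of lines. Indeed, by Furstenberg's theorem \cite{Fu63}, either the two exponents differ, or the matrices are similarities for a common inner product. In the second case there is a single block, and it is conformal. The theorem also shows that Bernoulli measures on Gatzouras--Lalley carpets are uniformly scaling, as are those on Bara\'nski carpets when the two exponents differ. Taking $s=1$ recovers Theorem \ref{bkpw}.

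Hochman \cite{Ho} proved that the distributions generated by any measure are, at almost every point, fractal distributions in his sense. The distributions $L_xP$ above are therefore ergodic fractal distributions.

Two questions remain. We have not classified the scaling measures among those with a non-conformal Oseledets block. Theorem \ref{counter} shows that in this case the eccentricity of cylinders can oscillate slowly enough to destroy convergence. We have also not treated general ergodic measures on the symbolic space. The quasi-Bernoulli property enters the convergence proof through Lemmas \ref{compact} and \ref{cheap}. Without the first of these we have no control over the tail factors, on which the limit of the multiple averages depends.

\end{document}
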